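# Size-minimizing integral currents in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact oriented $C^1$ submanifold of codimension two in $\mathbb R^{n+1}$, without boundary, bounds an integral current of least size. This holds for every $n\ge2$ and every continuous convex even integrand comparable to area. The problem was open even for smooth curves in $\mathbb R^3$. We also show that some hypothesis on the boundary is necessary: for $n\ge3$ there is an integral $(n-1)$-cycle, smooth outside one point, that bounds no size-minimizing integral current. The existence proof applies a comparison, resembling the cup comparison of De Lellis, Ghiraldin and Maggi, to the level sets of a potential.

## 1. Introduction

Throughout, $n\ge2$ and $m=n+1$, and integral currents have compact support. An integral $n$-current $T$ in $\mathbb R^m$ is given by a rectifiable set $\Sigma_T$, a unit normal $\nu$ and an integer multiplicity $\theta\ge1$. Its mass and size are
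$$\mathbf M(T)=\int_{\Sigma_T}\theta\,d\mathcal H^n,\qquad \mathbf S(T)=\mathcal H^n(\Sigma_T).$$
An *integrand* is a continuous function $F$ on $\mathbb R^m\times\mathbb R^m$ such that each $F(x,\cdot)$ is a norm and $\lambda|\eta|\le F(x,\eta)\le\lambda^{-1}|\eta|$ for some $\lambda>0$. We set
$$\mathbf S_F(T)=\int_{\Sigma_T}F(x,\nu)\,d\mathcal H^n.$$

Size was introduced by Almgren [1]. Unlike mass minimizers, size minimizers in $\mathbb R^3$ can have the singularities seen in soap films. The size Plateau problem asks whether a given integral cycle bounds an integral current of least size. The difficulty is that size does not control multiplicity, so the Federer–Fleming compactness theorem does not apply. David [5], [6, §2.5] points out that no general existence result is known even for a smooth curve in $\mathbb R^3$; see also [11, 12].

### Previous results

- Morgan [18] proved existence in codimension one for smooth boundaries lying on the boundary of a convex body. To our knowledge this is the best previous result for a prescribed boundary.
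- De Pauw and Hardt [10] proved existence for functionals between mass and size.
- The corresponding problems for *closed sets* have solutions, by De Pauw [9], Fang [11], Harrison and Pugh [16], and De Lellis, Ghiraldin and Maggi [7].
- De Pauw [9] and Fang, Feuvrier and Liu [12] showed that the size problem and Reifenberg's problem for sets have the same infimum. The paper [12] also obtains size minimizers in $\mathbb R^3$ when the boundary is free to move on a closed $C^{1,\alpha}$ surface.
- Recently Tissot [20], extending work of Brakke [3], found least-perimeter fundamental domains in infinite normal covers of link complements. De Lellis and Glaudo [8] classified the minimizing cones in $\mathbb R^3$ that contain a given boundary line.

The results on sets and fundamental domains do not show that the minimizer carries a current of finite mass. That is the step supplied here.

### New results

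**Theorem A.** *Let $\Gamma\subset\mathbb R^{n+1}$ be a compact oriented embedded $C^1$ submanifold of dimension $n-1$, without boundary and not necessarily connected. For every integrand $F$, the functional $\mathbf S_F$ attains its minimum among integral currents $T$ with $\partial T=[\![\Gamma]\!]$.*

*For the Euclidean size in $\mathbb R^3$, the same holds if $\Gamma$ is an embedded piecewise $C^1$ link whose corners have nonzero angles.*

Call a compact set $K\supset\Gamma$ *spanning* if it meets every smooth embedded loop in $\mathbb R^{n+1}\setminus\Gamma$ that has nonzero linking number with $[\![\Gamma]\!]$. This is one of the spanning conditions covered by [7, Theorem 4].

**Corollary B.** *Let $\Gamma$ be as in Theorem A. Every spanning set of least $\mathcal H^n$ measure agrees, up to an $\mathcal H^n$-null set, with the support of an $\mathbf S$-minimizing integral current with boundary $[\![\Gamma]\!]$. Conversely, the support of every such current is a spanning set of least measure.*

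For arbitrary integral cycles the answer to the size Plateau problem is negative.

**Theorem C.** *For every $n\ge3$ there is an integral $(n-1)$-cycle $Z$ in $\mathbb R^{n+1}$ that bounds no $\mathbf S$-minimizing integral current. It is a sum of countably many disjoint round spheres of multiplicity one, accumulating only at the origin.*

Orthogonal projections do not increase size, so $Z$ is also a counterexample in every higher codimension. We do not settle the case of smooth boundaries in higher codimension, or that of arbitrary integral cycles in $\mathbb R^3$.

### Method

The idea of [7] is to give up compactness in the class of competitors. One passes to the limit in the area measures and extracts information from elementary comparisons. In the *cup* comparison, one pays for part of the boundary of a ball and in return deletes part of the surface. The coarea formula and an isoperimetric inequality then close the estimate.

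Section 3 uses this comparison and the compactness of Caccioppoli partitions to obtain a minimizer whose mass might be infinite. The new step is in Section 4. There we build cup-like competitors over the superlevel sets $\{\varphi>t\}$ of a potential. Paying for one level set lets us delete all sheets of one chosen multiplicity $j$ across which $\varphi$ jumps over $t$.

A weighted average over $t$ and $j$ loses a factor $3$. A Hardy inequality gains a factor arbitrarily close to $4$. This bounds the mass. No monotonicity formula or regularity theory is used.

Several ingredients have precedents. Level sets of real potentials were used for mass minimization by Hardt and Pitts [15]. Cutting off a region and merging it with a neighbour appears in work of Choe [4] and Leonardi [17]. Restoring compactness by translating pieces separately, as in Proposition 3.2, is a known device; see [14, 20].

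## 2. The relaxed problem

Using the Hodge star, we identify $n$-currents of finite mass with $\mathbb R^m$-valued measures. Thus an integral current is $T=\theta\nu\,\mathcal H^n\llcorner\Sigma_T$. Inclusions between $n$-dimensional sets are understood up to $\mathcal H^n$-null sets. For a set $E$ of finite perimeter, $\nu_E$ is the inner normal, and
$$P_F(E;V)=\int_{V\cap\partial^*E}F(x,\nu_E)\,d\mathcal H^n.$$

We use the standard theory of $BV$ functions [2], and in particular the following facts.

**(F1)** An integer rectifiable $n$-current of finite mass with no boundary in a ball $U$ equals $Dv$ in $U$, for some $v\in BV(U;\mathbb Z)$. The integral $n$-cycles in $\mathbb R^m$ are exactly the measures $Du$ with $u\in BV(\mathbb R^m;\mathbb Z)$ of compact support. See [19, §27].

**(F2)** A *Caccioppoli partition* is a countable partition whose cells have finite total perimeter. In such a partition, $\mathcal H^n$-almost every point is a density point of one cell or lies in the reduced boundary of exactly two cells [2, Theorem 4.17].

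**(F3)** Consider a sequence of Caccioppoli partitions of a ball with bounded total perimeter, the cells being ordered by decreasing volume. Then a subsequence converges in measure, cell by cell, to a Caccioppoli partition [2, Theorem 4.19 and Remark 4.20].

Call an integer-valued function *piecewise constant* if its level sets form a Caccioppoli partition. By (F2), such a function $u$ has a jump set $J_u$ of finite $\mathcal H^n$ measure, with a normal $\nu_u$ and traces $u^\pm$. Integer-valued $BV$ functions are piecewise constant, and so is the sum of two piecewise constant functions. Let $\mathcal U$ be the class of piecewise constant functions on $\mathbb R^m$ with compact support. They need not be integrable.

Fix an integral $(n-1)$-cycle $Z$ and an integral current $T_0=\tau_0\,\mathcal H^n$ with $\partial T_0=Z$. Here $\tau_0=0$ outside $\Sigma_{T_0}$. For $u\in\mathcal U$ define
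$$\tau_u=\tau_0+(u^+-u^-)\nu_u\mathbf 1_{J_u},\qquad \Sigma_u=\{\tau_u\ne0\},$$
$$\mu_u=F\big(x,\tau_u/|\tau_u|\big)\,\mathcal H^n\llcorner\Sigma_u,\qquad \mathcal S(u)=\mu_u(\mathbb R^m).$$
Note that $J_u\subset\Sigma_u\cup\Sigma_{T_0}$.

By (F1), every integral current $T$ with boundary $Z$ has the form $T_0+Du$ with $u\in\mathcal U$, and then $\mathbf S_F(T)=\mathcal S(u)$. Conversely, suppose that $u\in\mathcal U$ satisfies
$$\int|\tau_u|\,d\mathcal H^n<\infty.\tag{2.1}$$
Then the truncations of $u$ are bounded in $BV$, so $u\in BV$. Hence $T_0+Du=\tau_u\mathcal H^n$ is an integral current with boundary $Z$.

It therefore suffices to find a minimizer of $\mathcal S$ on $\mathcal U$ that satisfies (2.1).

## 3. Cups over balls and relaxed minimizers

Let $v$ be piecewise constant in an annulus. For almost every $r$, its restriction to the sphere $\partial B_r$ is piecewise constant, with jump set contained in $J_v\cap\partial B_r$ up to an $\mathcal H^{n-1}$-null set. Let $k$ be the value it takes on the largest cell. Apply the isoperimetric inequality on the sphere to each of the other cells and sum, as in [7, Lemma 9]. This gives
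$$\mathcal H^n(\partial B_r\cap\{v\ne k\})\le C\,\mathcal H^{n-1}(J_v\cap\partial B_r)^{n/(n-1)}.\tag{3.1}$$

**Lemma 3.1.**

*(a) For each $A$ there is $R'$ with the following property. If $u\in\mathcal U$ and $\mathcal S(u)\le A$, then some $u'\in\mathcal U$ vanishing outside $B_{R'}$ has $\mathcal S(u')\le\mathcal S(u)$.*

*(b) There is $c_0=c_0(n,\lambda)>0$ such that every $\mathbf S_F$-minimizing integral current $T$ satisfies*
$$\mathcal H^n(\Sigma_T\cap B_r(x))\ge c_0r^n\qquad\text{for }x\in\operatorname{spt}T,\quad r<\operatorname{dist}(x,\operatorname{spt}\partial T).$$
*In particular, $\operatorname{spt}T\subset\Sigma_T\cup\operatorname{spt}\partial T$ up to an $\mathcal H^n$-null set.*

*Proof.* (a) Choose $R$ with $\operatorname{spt}T_0\subset B_R$. For $r\ge R$ let $f(r)=\mathcal H^n(J_u\setminus B_r)$, so that $f\le A/\lambda$. The coarea inequality gives $\mathcal H^{n-1}(J_u\cap\partial B_r)\le|f'(r)|$ for almost every $r>R$. With $k$ as in (3.1), the function $u_r=(u-k)\mathbf 1_{B_r}$ satisfies
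$$\mathcal S(u_r)\le\mathcal S(u)-\lambda f(r)+C|f'(r)|^{n/(n-1)}.$$
Suppose that $\mathcal S(u_r)>\mathcal S(u)$ for almost every $r\in(R,R')$. Then $f'\neq0$ almost everywhere on this interval, so $f>0$ there, and $(f^{1/n})'\le-c$ almost everywhere. Since $f$ is nonincreasing, $c(R'-R)\le(A/\lambda)^{1/n}$. Any larger $R'$ has the required property.

(b) Write $T=Dv$ in the largest ball about $x$ that misses $\operatorname{spt}\partial T$. Let $f(r)=\mathcal H^n(\Sigma_T\cap B_r(x))$, which is positive. Comparing $T$ with $T+D\big((k-v)\mathbf 1_{B_r(x)}\big)$ gives $f\le C(f')^{n/(n-1)}$ almost everywhere. Integration proves the bound. The last assertion holds because $\Sigma_T$ has density zero at $\mathcal H^n$-almost every point outside it. ∎

**Proposition 3.2.** *If $\mathcal H^n(\operatorname{spt}Z)=0$, then $\mathcal S$ attains its minimum on $\mathcal U$.*

*Proof.* By Lemma 3.1(a), there is a minimizing sequence $u_h$ vanishing outside a fixed ball $B_{R'}$. After passing to a subsequence, $\mu_{u_h}\overset{*}{\rightharpoonup}\mu$, where $\mu(\mathbb R^m)=\inf\mathcal S$.

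Order the level sets $E_i^h$ of $u_h$ in $B_{R'+1}$ by decreasing volume, adding empty cells if necessary. Let $k_i^h$ be the value of $u_h$ on $E_i^h$. The numbers $\mathcal H^n(J_{u_h})$ are bounded. By (F3) and a diagonal argument we may assume the following.

- The cells $E_i^h$ converge in measure to the cells $E_i$ of a Caccioppoli partition.
- The cell containing $B_{R'+1}\setminus B_{R'}$ has a fixed index $i_0$.
- For all $i,l$, the sequence $k_i^h-k_l^h$ is either eventually constant or tends to infinity in absolute value.

Call $i$ and $l$ equivalent if $k_i^h-k_l^h$ is eventually constant. Choose one representative in each class, with $i_0$ among the representatives, and let $a(i)$ be the representative of $i$. Define
$$u=\lim_h\,\big(k_i^h-k_{a(i)}^h\big)\quad\text{on }E_i,$$
and $u=0$ outside $B_{R'+1}$. Then $u\in\mathcal U$.

Let $U$ be a ball that misses $\operatorname{spt}Z$, and write $T_0=Dv$ in $U$. For every $u'\in\mathcal U$ and every open $V\subset U$, (F2) gives
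$$\mu_{u'}(V)=\tfrac12\sum_{p\in\mathbb Z}P_F(\{u'+v=p\};V).$$
Regard the exterior of $B_{R'+1}$ as part of the cell with index $i_0$. For each representative $a$ and each $p\in\mathbb Z$, the sets $\{u_h+v=k_a^h+p\}$ converge in measure in $U$ to
$$A_{a,p}=\{u+v=p\}\cap\bigcup_{a(i)=a}E_i.$$
For finitely many distinct pairs $(a,p)$, the integers $k_a^h+p$ are distinct when $h$ is large. Moreover, the partition $\{A_{a,p}\}$ refines the level-set partition of $u+v$. Lower semicontinuity of $P_F$ [2, Theorem 2.38] therefore gives, for $V\Subset U$,
$$\mu_u(V)\le\tfrac12\sum_{a,p}P_F(A_{a,p};V)\le\liminf_h\mu_{u_h}(V)\le\mu(\overline V).$$
Hence $\mu_u\le\mu$ outside $\operatorname{spt}Z$. Since $\mu_u(\operatorname{spt}Z)=0$, we obtain $\mathcal S(u)\le\inf\mathcal S$. ∎

## 4. Cups over level sets and the mass estimate

**Definition 4.1.** The cycle $Z$ satisfies the *Hardy condition with constant $\kappa$* at a point $p$ if there are a ball $U$ about $p$, a function $\psi\in BV(U)$ and a field $\xi\in L^1(U;\mathbb R^m)$ such that $D\psi=T_0+\xi\,dx$ in $U$ and
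$$\int v\,F(x,\xi)\,dx\le\kappa\int F(x,\nabla v)\,dx\qquad\text{for all }0\le v\in C_c^1(U).\tag{4.1}$$

By (F1), the condition does not depend on the choice of $T_0$, and it holds with $\xi=0$ at every point outside $\operatorname{spt}Z$.

**Theorem 4.2.** *Suppose that at every point $Z$ satisfies the Hardy condition with some constant less than $1/3$. Then every minimizer of $\mathcal S$ on $\mathcal U$ satisfies (2.1).*

The proof has five steps.

### Step 1. A global potential

We construct compactly supported $\psi\in BV(\mathbb R^m)$, $\xi\in L^1$ and $0\le e\in L^m$, and a constant $\kappa<1/3$, such that $D\psi=T_0+\xi\,dx$ and
$$\int v\,F(x,\xi)\,dx\le\kappa\int F(x,Dv)+\int v\,e\,dx\tag{4.2}$$
for every bounded, compactly supported $v\in BV$ with $v\ge0$. Here $\int F(x,Dv)$ means $\int F(x,dDv/d|Dv|)\,d|Dv|$.

Choose $R$ with $\operatorname{spt}T_0\subset B_R$. Cover $\overline B_R$ by finitely many balls $U_i$, $i\ge1$, with data $\psi_i,\xi_i$ as in Definition 4.1. Let $\kappa<1/3$ be the largest of their constants. Add the set $U_0=\mathbb R^m\setminus\overline B_R$, with $\psi_0=0$ and $\xi_0=0$.

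Take a subordinate smooth partition of unity $\chi_i$ and put $\psi=\sum\chi_i\psi_i$. Then $D\psi=T_0+\xi\,dx$, where
$$\xi=\sum\chi_i\xi_i+\zeta,\qquad \zeta=\sum\psi_i\nabla\chi_i.$$

We claim that $\zeta\in L^m$. Near a given point $x$, only the indices $i$ with $x\in\operatorname{spt}\chi_i$ contribute. If $l$ is one of them, then $\zeta=\sum(\psi_i-\psi_l)\nabla\chi_i$ near $x$. There $\psi_i-\psi_l$ is in $W^{1,1}$, with gradient $\xi_i-\xi_l$. Testing (4.1) with cutoff functions gives
$$\int_{B_r(y)}|\xi_i-\xi_l|\le Cr^{m-1}$$
for $y$ near $x$ and $r$ small. By the Poincaré inequality, $\psi_i-\psi_l$ has bounded mean oscillation near $x$. By the John–Nirenberg inequality it is in $L^m$ near $x$. Since $\zeta$ has compact support, the claim follows.

For $0\le v\in C_c^1$, apply (4.1) to each $\chi_iv$ and sum. This gives (4.2) with
$$e=F(x,\zeta)+\kappa\sum F(x,\nabla\chi_i).$$
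Mollification and Reshetnyak's continuity theorem [2, Theorem 2.39] extend (4.2) to the stated class of $v$.

### Step 2. The potential of a minimizer

Let $u$ minimize $\mathcal S$. Write
$$\Sigma=\Sigma_u,\qquad\mu=\mu_u,\qquad\theta=|\tau_u|,\qquad\nu=\tau_u/\theta,\qquad\varphi=u+\psi.$$
The function $\varphi$ has compact support and is finite almost everywhere.

The singular part of $D\psi$ is $T_0$. Hence $\varphi$ has an approximate limit at $\mathcal H^n$-almost every point outside $\Sigma$. At $\mathcal H^n$-almost every point of $\Sigma$ it has traces with respect to $\nu$, and
$$\varphi^+-\varphi^-=\theta\in\{1,2,\dots\}.$$

For $L\in\mathbb N$, let $\varphi_L$ be the truncation of $\varphi$ at $\pm L$. We claim that
$$\varphi_L\in SBV,\qquad \nabla\varphi_L=\xi\,\mathbf 1_{\{|\varphi|<L\}},\qquad J_{\varphi_L}\subset\Sigma.\tag{4.3}$$
By the coarea formula, there is $s\in(0,1)$ with $\lfloor\psi+s\rfloor\in BV$. Write $\varphi=u'+\psi'$, where $u'=u+\lfloor\psi+s\rfloor\in\mathcal U$. Then $\psi'\in SBV$, $|\psi'|\le1$ and $\nabla\psi'=\xi$.

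Truncating $u'$ at $\pm(L+1)$ does not change $\varphi_L$. The truncated $u'$ is a finite linear combination of indicator functions of sets of finite perimeter. The chain rule now gives (4.3).

Consequently $E_t=\{\varphi>t\}$ has finite perimeter for almost every $t$. Set
$$g(t)=\int_{\partial^*E_t\setminus\Sigma}F(x,\nu_{E_t})\,d\mathcal H^n.$$
Apply the coarea formula to $\varphi_L$ on the complement of $\Sigma$, and let $L\to\infty$. For every Borel function $a\ge0$ this gives
$$\int_{\mathbb R}a(t)g(t)\,dt=\int a(\varphi)F(x,\xi)\,dx.\tag{4.4}$$
In particular,
$$G_0:=\int_{\mathbb R}g\,dt=\int F(x,\xi)\,dx<\infty.$$

### Step 3. The cup inequality

For almost every $t$ and every integer $j\ge1$, we claim that
$$\mu\big(\{\theta=j,\ \varphi^-<t<\varphi^+\}\big)\le g(t).\tag{4.5}$$

Take $u'=u-j\mathbf 1_{E_t}$ if $t>0$, and $u'=u+j\mathbf 1_{\mathbb R^m\setminus E_t}$ if $t<0$. In both cases $u'\in\mathcal U$ and
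$$\tau_{u'}=\tau_u-j\,\nu_{E_t}\mathbf 1_{\partial^*E_t}.$$
Let $Y$ be the set on the left of (4.5). Almost every point of $Y$ lies in $\partial^*E_t$ and has $\nu_{E_t}=\nu$. Hence $\tau_{u'}=0$ on $Y$, and
$$\Sigma_{u'}\subset(\Sigma\setminus Y)\cup(\partial^*E_t\setminus\Sigma).$$
Therefore $\mathcal S(u)\le\mathcal S(u')\le\mathcal S(u)-\mu(Y)+g(t)$, which is (4.5).

### Step 4. Averaging

Define two even functions on $\mathbb R$:
$$\alpha(s)=\mathbf 1_{\{|s|\ge1/3\}},\qquad
\beta(s)=\begin{cases}0,&|s|<1/2,\\2,&1/2\le|s|<1,\\1,&|s|\ge1.\end{cases}$$
They satisfy
$$\sum_{j\ge1}\alpha(t/j)\le3|t|,\qquad
\sum_{j\ge1}\beta(t/j)=2\lfloor2|t|\rfloor-\lfloor|t|\rfloor\le3|t|+1.\tag{4.6}$$
For every real $y$ they also satisfy
$$\int_y^{y+1}\alpha\ge\frac13,\qquad\int_y^{y+1}\beta\ge\big|\,|y+1|-|y|\,\big|.\tag{4.7}$$
The first inequality is clear. For the second, symmetry lets us assume $y\ge-1/2$. On the intervals $[-\frac12,0]$, $[0,\frac12]$, $[\frac12,1]$ and $[1,\infty)$, the integral equals $2y+1$, $1+y$, $2-y$ and $1$, respectively. The right side is $\min\{2y+1,1\}$.

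Fix $L\in\mathbb N$ and put
$$\rho(t)=\min\{1,L/|t|\},\qquad w(t)=|t|\rho(t)=\min\{|t|,L\}.$$
On $\Sigma$ let $\rho_*=\rho(\max\{|\varphi^+|,|\varphi^-|\})$. This is the minimum of $\rho$ on $[\varphi^-,\varphi^+]$. Define
$$G_L=\int_{\mathbb R}w\,g\,dt,\qquad
Q_L=\int\rho_*\,\big|\,|\varphi^+|-|\varphi^-|\,\big|\,d\mu.$$
Note that $G_L\le LG_0<\infty$.

Let $b$ be $\alpha$ or $\beta$. Multiply (4.5) by $\rho(t)b(t/j)$, sum over $j$ and integrate in $t$. By Tonelli's theorem,
$$\int\rho_*\bigg(\int_{\varphi^-}^{\varphi^+}b(t/\theta)\,dt\bigg)d\mu
\le\int_{\mathbb R}g(t)\rho(t)\sum_{j\ge1}b(t/j)\,dt.$$
In the inner integral on the left, $t/\theta$ ranges over an interval of length one. So (4.6) and (4.7) give
$$\int\rho_*\,\theta\,d\mu\le9G_L\tag{4.8}$$
when $b=\alpha$, and
$$Q_L\le3G_L+G_0\tag{4.9}$$
when $b=\beta$.

### Step 5. Absorption

Let $v=w(\varphi)=|\varphi_L|$. For $0\le t_1\le t_2$ we have $w(t_2)-w(t_1)\le\rho(t_2)(t_2-t_1)$, because $\rho(t_1)\ge\rho(t_2)$. Together with (4.3), this gives
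$$\int F(x,Dv)\le G_0+Q_L.$$
By the Sobolev inequality, $\|v\|_{m/(m-1)}\le C(G_0+Q_L)$, with $C=C(n,\lambda)$.

Now use (4.4), (4.2) and Hölder's inequality. For every $s>0$,
$$G_L=\int v\,F(x,\xi)\,dx
\le\Big(\kappa+C\,\|e\,\mathbf 1_{\{|\varphi|>s\}}\|_m\Big)(G_0+Q_L)+s\|e\|_1.$$
Since $\varphi$ is finite almost everywhere, we can fix $s$, independently of $L$, so that the first parenthesis equals some $\kappa'<1/3$. By (4.9),
$$G_L\le3\kappa'G_L+2\kappa'G_0+s\|e\|_1.$$
As $G_L$ is finite and $3\kappa'<1$, it follows that $\sup_LG_L<\infty$.

Finally, $\rho_*\uparrow1$ as $L\to\infty$. Monotone convergence in (4.8) gives $\int\theta\,d\mu<\infty$. This implies (2.1) and proves Theorem 4.2. ∎

## 5. Proofs of Theorem A and Corollary B

**Lemma 5.1.** *Suppose that near $p$ the cycle $Z$ is an oriented $C^1$ submanifold $\Gamma$ with multiplicity one. Then, for every integrand $F$, the Hardy condition holds at $p$ with any constant $\kappa>1/4$.*

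*Proof.* Choose orthonormal coordinates $x=(y,z)\in\mathbb R^{n-1}\times\mathbb R^2$ centred at $p$, with $T_p\Gamma=\{z=0\}$. Let $F_0=F(p,\cdot)$, and let $F_1(\eta)=F_0((0,\eta))$ for $\eta\in\mathbb R^2$.

*The flat case.* Let $W\subset\mathbb R^2$ be the symmetric convex body with support function $F_1$, and let $\|\cdot\|$ be the norm with unit ball $W$. For $\arg z\in(0,2\pi)$ define
$$\omega(z)=\frac{|W\cap\{z':0<\arg z'<\arg z\}|}{|W|}.$$
This function is bounded and jumps by one across the positive horizontal half-axis. The polar formula for area gives
$$\nabla\omega(z)=\frac{z^\perp}{2|W|\,\|z\|^2}.$$

If $z_1,z_2\in W$, then $W$ contains the parallelogram with vertices $\pm z_1,\pm z_2$. Hence $|\det(z_1,z_2)|\le|W|/2$. It follows that $F_1(z^\perp)\le\|z\|\,|W|/2$, and so
$$F_1(\nabla\omega)\le\frac1{4\|z\|}.$$
For $0\le V\in C_c^1(\mathbb R^2)$, integration by parts in polar coordinates gives
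$$\int\frac{V}{\|z\|}\,dz=-\int\frac{z}{\|z\|}\cdot\nabla V\,dz\le\int F_1(\nabla V)\,dz.$$

Given $0\le v\in C_c^1(\mathbb R^m)$, apply this to $V(z)=\int v(y,z)\,dy$. Since $(0,\nabla V)=\int\nabla v\,dy$, the triangle inequality for $F_0$ yields
$$\int\frac{v}{\|z\|}\,dx\le\int F_0(\nabla v)\,dx,
\qquad\text{hence}\qquad
\int v\,F_1(\nabla\omega)\,dx\le\frac14\int F_0(\nabla v)\,dx.\tag{5.1}$$

*The general case.* Near $p$, write $\Gamma=\{z=a(y)\}$, where $a$ is $C^1$ and $Da(0)=0$. Let $\omega_1=\pm\omega(z-a(y))$. In a small ball $U$ we have $D\omega_1=P+\xi\,dx$, where $\xi\in L^1$ and $P$ is a $C^1$ half-hypersurface with multiplicity one. Choose the sign so that $\partial P=Z$ in $U$.

By (F1), $T_0-P=Dv_0$ in $U$ for some $v_0\in BV(U)$. Then $\psi=v_0+\omega_1$ satisfies $D\psi=T_0+\xi\,dx$.

The map $(y,z)\mapsto(y,z-a(y))$ is a $C^1$ diffeomorphism whose differential at $p$ is the identity, and $F$ is continuous. Changing variables in (5.1) therefore gives (4.1), with a constant that tends to $1/4$ as $U$ shrinks. ∎

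**Lemma 5.2.** *Let $m=3$ and $F(x,\eta)=|\eta|$. At a corner of nonzero angle of an embedded piecewise $C^1$ curve, the Hardy condition holds with any constant $\kappa>1/\pi$.*

*Proof.* First let the curve consist of two rays bounding a planar sector. Let $\omega(x)$ be the signed solid angle under which the sector is seen from $x$, divided by $4\pi$. This function is bounded, is smooth off the sector, and jumps by one across it. Up to sign, its gradient is the Biot–Savart field of the two rays.

Let $d_i$ be the distance to the line containing the $i$-th ray. Then
$$|\nabla\omega|\le\sum_{i=1}^2\frac1{4\pi}\int_{\mathbb R}\frac{d_i\,ds}{(d_i^2+s^2)^{3/2}}
=\frac1{2\pi d_1}+\frac1{2\pi d_2}.$$
The first inequality in (5.1) gives $\int v|\nabla\omega|\le\pi^{-1}\int|\nabla v|$ for $0\le v\in C^1_c$.

For a general corner, placed at the origin, let $\gamma_1,\gamma_2$ be the two arcs leaving it, with unit tangents $e_1,e_2$. If $e_1=-e_2$, the curve is $C^1$ and Lemma 5.1 applies. Otherwise complete $e_1,e_2$ to a basis with a vector $e_3$, and extend each $\gamma_i$ linearly to negative parameters. The map
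$$t_1e_1+t_2e_2+t_3e_3\longmapsto\gamma_1(t_1)+\gamma_2(t_2)+t_3e_3$$
is $C^1$, has the identity as its differential at $0$, and takes the rays to the arcs. We conclude as in Lemma 5.1. ∎

**Proof of Theorem A.** Both $1/4$ and $1/\pi$ are less than $1/3$, so Theorem 4.2 applies to $Z=[\![\Gamma]\!]$. Proposition 3.2 provides a minimizer $u$ of $\mathcal S$, and Theorem 4.2 shows that it satisfies (2.1). By Section 2, $T_0+Du$ is an integral current that minimizes $\mathbf S_F$. ∎

**Proof of Corollary B.** Take $F(x,\eta)=|\eta|$. Let $\sigma$ be the least size, which equals $\min\mathcal S$ by the preceding proof.

Let $T$ be a size minimizer. A loop that misses $\operatorname{spt}T$ has linking number zero with $\partial T$, so $\operatorname{spt}T$ is spanning. By Lemma 3.1(b), $\mathcal H^n(\operatorname{spt}T)=\sigma$.

Now let $K$ be any spanning set with $\mathcal H^n(K)<\infty$, and put $\Omega=\mathbb R^m\setminus K$. By (F1), $T_0$ has local integer-valued primitives in $\Omega$, unique up to integer constants. Their monodromy along a loop is, up to sign, the linking number of the loop with $[\![\Gamma]\!]$.

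Since $m\ge3$, each loop in $\Omega$ is homotopic in $\Omega$ to a smooth embedded loop. As $K$ is spanning, the monodromy vanishes. Hence there is $u\in BV_{\rm loc}(\Omega;\mathbb Z)$ with $Du=-T_0$ in $\Omega$. After subtracting a constant, $u$ vanishes outside a bounded set.

The essential boundary of each level set of $u$ lies in $K\cup\Sigma_{T_0}$. By Federer's criterion [13, 4.5.11], each level set has finite perimeter. A point belongs to at most two of their reduced boundaries, so the total perimeter is at most $2\mathcal H^n(K\cup\Sigma_{T_0})$. Thus $u\in\mathcal U$. Moreover $\Sigma_u\subset K$, so
$$\sigma\le\mathcal S(u)\le\mathcal H^n(K).$$

Therefore $\sigma$ is the least measure of a spanning set. If $K$ attains it, then $u$ minimizes $\mathcal S$ and $\Sigma_u=K$ up to a null set. By Theorem 4.2, $T_0+Du$ is a size-minimizing integral current. By Lemma 3.1(b), its support agrees with $K$ up to a null set. ∎

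## 6. A cycle that bounds no size minimizer

In this section $n\ge3$, size is Euclidean, and the positive constants $c,C$ depend only on $n$.

The building block is a long row of closely spaced spheres. Any filling of small size stays close to the tube through these spheres, and its multiplicity must accumulate along the tube.

**Lemma 6.1.** *For every sufficiently small $\varepsilon>0$ there is a finite sum $Z_\varepsilon$ of disjoint oriented round $(n-1)$-spheres in $B_2$, each with multiplicity one, such that*
$$\mathbf M(Z_\varepsilon)\le C\varepsilon^{1/12},$$
*and every size-minimizing integral current with boundary $Z_\varepsilon$ has mass at least $c\,\varepsilon^{-1/6}$.*

*Proof.* We work in the ball $B_{2/\varepsilon}$ and rescale at the end.

*Construction.* Put
$$\delta=\varepsilon^{\,n-7/3},\qquad q=\lfloor\varepsilon^{-5/4}/\delta\rfloor,\qquad N=q\delta.$$
Since $n\ge3$,
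$$\delta\to0\quad\text{and}\quad\delta^2N\le\varepsilon^{1/12}\to0\qquad\text{as }\varepsilon\to0.\tag{6.1}$$

Consider the helix
$$t\mapsto\varepsilon^{-1}(\cos t,\ \sin t,\ \varepsilon^{1/4}t,\ 0,\dots,0),\qquad0\le t\le\varepsilon^{-1/4}.$$
It has length at least $N$ and curvature at most $\varepsilon$. Points whose parameters differ by at least $1$ are at distance at least $\varepsilon^{-3/4}$.

Let $\gamma:[0,N]\to\mathbb R^m$ parametrize an initial arc by arclength. Let $e_1,\dots,e_n$ be an orthonormal normal frame that is parallel for the normal connection. For small $\varepsilon$, the map
$$(s,r,z)\longmapsto\gamma(s)+(1+r)\sum_i z_ie_i(s)$$
embeds $[0,N]\times(-\frac12,\frac12)\times S^{n-1}$ in $B_{2/\varepsilon}$. In these coordinates the Euclidean metric is
$$\big(1-(1+r)\,k(s)\cdot z\big)^2ds^2+dr^2+(1+r)^2g_{S^{n-1}},\qquad|k(s)|\le\varepsilon.$$
Let $e_s$ and $e_r$ be the unit vectors in the $s$ and $r$ directions. They are orthogonal.

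For $1\le i\le q$, set $f(s)=\min\{i,\,q+1-i\}$ on the interval $((i-1)\delta,i\delta)$. Each level set of $f$ has length at most $2\delta$. Define
$$T_0=f(s)\,e_r\,\mathcal H^n\llcorner\{r=0\}.$$
Its boundary is a sum of at most $q+1$ disjoint oriented unit spheres with multiplicity one. Its size $A$ is at most $CN$.

Let $T=T_0+Du$ be any integral current with the same boundary and $\mathbf S(T)\le A$. We will show that
$$\mathbf M(T)\ge cN^2/\delta.\tag{6.2}$$

*Slicing.* For $0<r<\frac12$, let $h(r,z)$ be the total number of points of $\Sigma_T$ on the two curves $s\mapsto(s,\pm r,z)$. Put
$$H_1=\int_0^{1/4}\!\!\int h\,dz\,dr,\qquad H_2=\int_{1/4}^{1/2}\!\int h\,dz\,dr.$$
Let $d(s,z)$ be the smaller of $\frac14$ and $\inf\{|r|:(s,r,z)\in\Sigma_T\}$.

Away from $\{r=0\}$ we have $T=Du$. In each slab $(i-1)\delta<s<i\delta$ we have $T=D(u+f\mathbf 1_{\{r>0\}})$. One-dimensional slicing of $BV$ functions [2, §3.11] therefore gives two facts about
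$$\Delta(s,r,z)=u(s,-r,z)-u(s,r,z).$$

1. For almost every $(r,z)$, the function $\Delta(\cdot,r,z)$ takes at most $h(r,z)+1$ values outside a null set.
2. For almost every $(s,r,z)$ with $0<r<d(s,z)$, we have $\Delta(s,r,z)=f(s)$.

Together they imply that $|\{s:d(s,z)>r\}|\le2\delta\,(h(r,z)+1)$ for almost every $(r,z)$. Integrating over $z$ and over $0<r<\frac14$, we get
$$\iint d\,ds\,dz\le C\delta(H_1+1).\tag{6.3}$$

*A lower bound for the size.* Let $\Sigma'$ and $\Sigma''$ be the parts of $\Sigma_T$ in the coordinate regions $\{|r|<\frac14\}$ and $\{\frac14<|r|<\frac12\}$. The area element of the hypersurface $\{r=\text{const}\}$ is
$$J(s,r,z)=\big(1-(1+r)k\cdot z\big)(1+r)^{n-1}.$$
It satisfies $J(s,0,z)\le2$ and $|\partial_rJ|\le C$. The area formula and (6.3) give
$$\begin{aligned}
\int_{\Sigma'}|\nu\cdot e_r|\,d\mathcal H^n
&=\iint\sum_{r:\,(s,r,z)\in\Sigma'}J(s,r,z)\,ds\,dz\\
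&\ge\iint\big(J(s,0,z)-C\,d(s,z)\big)\,ds\,dz\\
&\ge A-C_1\delta(H_1+1).
\end{aligned}$$
If the sum is empty, then $d=\frac14$, and the pointwise inequality used here holds once $C\ge8$. The area formula along the $s$-curves gives
$$\int_{\Sigma'}|\nu\cdot e_s|\,d\mathcal H^n\ge c_1H_1,\qquad\mathcal H^n(\Sigma'')\ge c_1H_2.$$

Choose $\eta=C_1\delta/c_1$, which is less than $1$ for small $\varepsilon$. Since $e_r\perp e_s$, we have
$$(1-\eta^2)|\nu\cdot e_r|+\eta|\nu\cdot e_s|\le1.$$
Consequently
$$A\ge\mathbf S(T)\ge(1-\eta^2)A-C_1\delta(H_1+1)+c_1\eta H_1+c_1H_2.$$
The terms containing $H_1$ cancel. Thus $H_2\le C(\delta^2N+\delta)$, which tends to zero by (6.1).

*A lower bound for the mass.* The function $h$ is integer-valued. So for small $\varepsilon$ it vanishes on at least half of $(\frac14,\frac12)\times S^{n-1}$. For almost every $(r,z)$ with $h(r,z)=0$, the function $\Delta(\cdot,r,z)$ is constant, and therefore
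$$\int_0^N|f(s)-\Delta(s,r,z)|\,ds\ge\min_{a\in\mathbb R}\int_0^N|f-a|\,ds\ge c\,\delta q^2.$$

The integrand on the left is at most the variation of $u+f\mathbf 1_{\{r>0\}}$ along the radial segment determined by $(s,z)$. The integral of this variation over $(s,z)$ is at most $C\,\mathbf M(T)$. Integrating over $(r,z)$ gives $\mathbf M(T)\ge c\,\delta q^2$, which is (6.2).

*Rescaling.* Let $Z_\varepsilon$ be the image of $\partial T_0$ under $x\mapsto\varepsilon x$. Then
$$\mathbf M(Z_\varepsilon)\le Cq\,\varepsilon^{n-1}\le C\varepsilon^{1/12}.$$
By (6.2), every size minimizer with boundary $Z_\varepsilon$ has mass at least $c\,\varepsilon^nN^2/\delta\ge c\,\varepsilon^{-1/6}$. ∎

**Proof of Theorem C.** For $i\ge1$ let $x_i=(10^{-i},0,\dots,0)$ and $\ell_i=10^{-i-1}$. Fix a small number $a>0$. Using scaled and translated copies of the cycles in Lemma 6.1, choose $Z_i$ supported in $B_{2\ell_i}(x_i)$ such that:

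- $\mathbf M(Z_i)\le a\,\ell_i^{\,n-1}$;
- every size-minimizing integral current with boundary $Z_i$ has mass at least $1$.

Each tail $Z^{(i)}=\sum_{j\ge i}Z_j$ is an integral cycle of mass at most $2a\,\ell_i^{\,n-1}$. By the isoperimetric inequality [13, 4.2.10], it bounds an integral current whose mass, and hence size, is at most $Ca^{n/(n-1)}\ell_i^n$. Choose $a$ so that this is less than $c_0\ell_i^n$, where $c_0$ is the constant of Lemma 3.1(b).

Suppose that $T^{(i)}$ is a size-minimizing integral current with boundary $Z^{(i)}$. The sphere $\partial B_{4\ell_i}(x_i)$ is at distance at least $2\ell_i$ from $\operatorname{spt}Z^{(i)}$. Since $\mathbf S(T^{(i)})<c_0\ell_i^n$, Lemma 3.1(b) shows that this sphere misses $\operatorname{spt}T^{(i)}$.

Restricting to the inside and the outside of the sphere, we obtain integral currents $T_i$ and $T^{(i+1)}$ with disjoint supports such that
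$$T^{(i)}=T_i+T^{(i+1)},\qquad\partial T_i=Z_i,\qquad\partial T^{(i+1)}=Z^{(i+1)}.$$
Size is subadditive, and it is additive for currents with disjoint supports. So both summands are size-minimizing for their own boundaries. In particular,
$$\mathbf M(T^{(i)})\ge1+\mathbf M(T^{(i+1)}).$$

If $Z=Z^{(1)}$ bounded a size-minimizing integral current, induction would show that its mass exceeds every integer. This is impossible. ∎
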